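\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm0}{Theorem}[section]
\newtheorem{prop0}[thm0]{Proposition}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definit}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
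\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\kbar}{\overline k}
\newcommand{\gp}{\Gal(\overline\Q_p/\Qp)}
\newcommand{\gF}{\Gal(\overline F/F)}
\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gl}{\mathfrak l}

\title{Mod $p$ automorphic forms and the tensor product of the fundamental representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The mod $p$ Langlands correspondence for $\GL_2(\Qp)$ is realized by an exact functor, due to Colmez (\cite{Co}), which recovers the local Galois representation from the cohomology of modular curves (\cite{Em}). For $G:=\GL_n(\Qp)$ with $n>2$ there is no correspondence yet, but there are natural candidates. If $\rbar$ is an automorphic mod $p$ Galois representation, the $\rbar$-eigenspace $\pi(\rbar)$ in the mod $p$ automorphic forms on a definite unitary group is an admissible smooth representation of $G$. The problem is to relate $\pi(\rbar)$ to the restriction $\rhobar$ of $\rbar$ to $\gp$.

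Breuil and Herzig (\cite[\S1, \S3.5]{BH}) predicted that $\pi(\rbar)$ is governed by
$$L^\otimes\circ\rhobar=\rhobar\otimes\Lambda^2\rhobar\otimes\cdots\otimes\Lambda^{n-1}\rhobar,$$
and asked whether some generalization of Colmez's functor sends $\pi(\rbar)$ to copies of this representation. For $\rhobar$ generic and upper triangular, they found in $\pi(\rbar)$ a counterpart of the ordinary part of $L^\otimes\circ\rhobar$ (see also \cite{En}). That part accounts for at most $n!$ of the $\prod_j\binom nj$ dimensions. Generalizations of Colmez's functor were then defined by Breuil (\cite{Br}) and Z\'abr\'adi (\cite{Za}). In \cite{BHHMS} the question was made into a conjecture about Breuil's functor, and cases were proved for $\GL_2$ over unramified extensions of $\Qp$. In this paper we construct a functor and prove that it takes the predicted value, for every $n$ and with no assumption on $\rhobar$.

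Let us define the functor. Let $C_0$ be the tilt of $\mathbb C_p$ and $\zeta\in C_0$ a compatible system of primitive $p$-power roots of unity. Let $\KK$ be the completed fraction field of $C_0\otimes_{\Fpbar}\cdots\otimes_{\Fpbar}C_0$ ($n-1$ factors), and $\zeta_i\in\KK$ the copy of $\zeta$ in the $i$-th factor. The group $N$ of upper unipotent matrices has a generic character $\psi(u):=\prod_i\zeta_i^{u_{i,i+1}}$. Put $N_0:=N\cap\GL_n(\Zp)$ and $\xi:={\rm diag}(p^{n-1},\dots,p,1)$, and let $\varphi$ be the Frobenius of $\KK$. For a smooth mod $p$ representation $\pi$ of $G$, we let $V(\pi)$ be the space of $v\in\pi\widehat\otimes_{\Fp}\KK$ such that
$$uv=\psi(u)v\quad(u\in N_0)\qquad\text{and}\qquad v=\sum_{u\in N_0/\xi N_0\xi^{-1}}\psi(u)^{-1}u\,\xi\,\varphi(v).$$
It is a representation of
$$\GG:=\gp\times_{\widehat\Z}\cdots\times_{\widehat\Z}\gp\qquad(n-1\text{ factors}),$$
hence of $\gp$ embedded diagonally. We write $V_C(\pi)\supseteq V(\pi)$ when $\KK$ is replaced by its completed algebraic closure $C$. Breuil's construction corresponds to the character with $\zeta_1=\cdots=\zeta_{n-1}$, whereas here the $\zeta_i$ are independent.

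Our local result is the following (Proposition \ref{ps} and Theorem \ref{local}).

\begin{thm0}\label{intro1}
There is a Serre subcategory $\CC$ of the category of admissible smooth mod $p$ representations of $G$, defined by equations on the characteristic variety, on which $V_C$ is exact and finite-dimensional. It contains the principal series, and
$$V\big(\Ind_{B^-}^G\chi_1\otimes\cdots\otimes\chi_n\big)=V_C\big(\Ind_{B^-}^G\chi_1\otimes\cdots\otimes\chi_n\big)\cong\boxtimes_{j=1}^{n-1}(\chi_1\cdots\chi_j).$$
\end{thm0}

Now let $F/F^+$ be a CM extension and $\mathsf G/F^+$ a definite unitary group as in \cite[\S4.1]{BH}. Let $v\vert p$ be a place with $F_v^+=\Qp$ and $U^v$ a sufficiently small level away from $v$ (see \S\ref{setting}). For $\rbar:\gF\to\GL_n(k)$, with $k$ finite of characteristic $p>2$, we have the eigenspace $\pi(\rbar):=S(U^v,k)[\m]$. Put
$$L(\rhobar):=\boxtimes_{j=1}^{n-1}\big(\Lambda^j\rhobar\otimes\omega^{j(j-1)/2}\big),$$
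a representation of $\GG$. Our main result is (Theorem \ref{main}):

\begin{thm0}\label{intro2}
Assume $\pi(\rbar)\ne0$ and:
\begin{enumerate}
\item[\textup{(H1)}] $\rbar$ is absolutely irreducible at some place of $F$ above an odd prime $\ell\ne p$ which splits completely in $F$;
\item[\textup{(H2)}] $\SL_n(k')\subseteq\rbar(\gF)\subseteq k^\times\GL_n(k')$ for a subfield $k'\subseteq k$ with $|k'|>4^n$.
\end{enumerate}
Then $\pi(\rbar)$ lies in $\CC$, the space $V(\pi(\rbar))=V_C(\pi(\rbar))$ is finite-dimensional and nonzero, and there is an isomorphism of representations of $\GG$,
$$V(\pi(\rbar))^{\oplus\dim L(\rhobar)}\cong L(\rhobar)^{\oplus\dim V(\pi(\rbar))}.$$
If some irreducible constituent of $L(\rhobar)\otimes\kbar$ has multiplicity one \textup{(}e.g.\ if $\rhobar$ is sufficiently generic\textup{)}, then $V(\pi(\rbar))\cong L(\rhobar)^{\oplus d}$ for an integer $d\ge1$.
\end{thm0}

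No semisimplification is taken, and the twists are exactly those of \cite{BH}. Indeed, the functor $\mathbf F:=V\vert_{\gp}\otimes\omega^{1^2+\cdots+(n-1)^2}$ takes on principal series the values prescribed in \cite[\S3.5]{BH}, and the last statement of the theorem gives
$$\mathbf F\big(\pi(\rbar)\otimes\omega^{1-n}\circ\det\big)\cong(L^\otimes\circ\rhobar)^{\oplus d}.$$
We do not compute Breuil's functor, we do not determine $d$, and we do not treat $p$-adic coefficients (see \S\ref{questions}).

The proof is guided by the geometric Casselman--Shalika formula (\cite{FGV}). The character $\psi$ determines $n-1$ distinct points $x_1,\dots,x_{n-1}$ of the Fargues--Fontaine curve. A Shimura variety of signature $(j,n-j)$ parametrizes modifications of vector bundles at one more point $x_0$, and its cohomology depends on $x_0$ through $\Lambda^j\rhobar$. In section \ref{geometry} we prove that its Whittaker coefficient is \emph{symmetric in $x_0$ and $x_j$}. So it also depends on $x_j$ through $\Lambda^j\rhobar$. To use this for all $j$, we need the same representation $\pi(\rbar)$ to occur in all signatures. We arrange this in section \ref{global} by uniformization at $\ell$. Finiteness and non-vanishing come from the infinitesimal character of completed cohomology (section \ref{functor} and Appendix \ref{appA}).

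We use as black boxes the work of Fargues and Scholze (\cite{FS}) and the Igusa stacks of \cite{Zh}, \cite{DHKZ1}, \cite{Ki}, \cite{DHKZ2}. Several ideas are also borrowed. Colmez's functor is interpreted as a Whittaker coefficient in \cite{JNW}, and related Fourier theory appears in \cite{AL2} and \cite{Ho}. Bounding a characteristic variety by the symbols of Casimir operators is an idea of Sorgdrager (\cite{So}, for $\GL_2$), which we combine with \cite{DPS}. Lemma \ref{slice} is modelled on the very stable Higgs bundles of \cite{HH}, and one of the norms in \S\ref{estimates} on the super-H\"older vectors of \cite{BR}. Our use of irreducible parameters at $\ell$ is close to arguments in \cite{AL1} and \cite{HS}. Appendix \ref{appB} is a variant of \cite{BLR}.

We end the introduction with notation. Throughout, $p$ is odd, $n\ge2$, and $B^-\subseteq G$ is the lower triangular subgroup. We put $K_0:=\GL_n(\Zp)$, $K_a:=1+p^a{\rm M}_n(\Zp)$ for $a\ge1$, $N_a:=N\cap K_a$, $B_a^-:=B^-\cap K_a$ and $D:=\dim N$. The $E_{ab}$ are the elementary matrices. We put $\lambda_j(x):={\rm diag}(x,\dots,x,1,\dots,1)$ with $j$ entries $x$, so that $\xi=\prod_{j<n}\lambda_j(p)$. The group $\Gamma:=\gp\times\varphi^\Z$ acts on $C_0$, and we define $\varepsilon:\Gamma\to\Qp^\times$ by $g(\zeta)=\zeta^{\varepsilon(g)}$. Representations of $\gp$ are inflated to $\Gamma$, and $\omega$ is the mod $p$ cyclotomic character. In class field theory, $p$ corresponds to a geometric Frobenius.

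\section{The functor $V$}\label{functor}

We define the functor $V$ and prove its finiteness, exactness and non-vanishing properties.

\subsection{Definition of the functor $V$}\label{definition}

We define the functor over any perfectoid base and compute it on principal series.

A \emph{perfectoid algebra} will be a perfect complete Tate $\Fp$-algebra $A$ with a power-multiplicative norm. We put $\Omega_A:=A/A^{\circ\circ}$, where $A^{\circ\circ}$ is the set of topologically nilpotent elements. Given a tuple $\kappa=(\kappa_1,\dots,\kappa_{n-1})$ of continuous homomorphisms $C_0\to A$, we put
$$t_i:=\kappa_i(\zeta)-1,\qquad\psi(u):=\prod_i(1+t_i)^{u_{i,i+1}}\quad(u\in N).$$
Let $\pi$ be a smooth representation of $G$ in characteristic $p$. We give $\pi_A:=\pi\widehat\otimes_{\Fp}A$ the supremum norm for an $\Fp$-basis of $\pi$, and let the Frobenius $\varphi$ act on the second factor. A superscript $N'=\psi$ denotes the vectors on which a subgroup $N'\subseteq N$ acts by $\psi$. For compact open subgroups $N'\subseteq N''$ of $N$, the \emph{trace} $\sum_{u\in N''/N'}\psi(u)^{-1}u$ sends eigenvectors for $N'$ to eigenvectors for $N''$. As $\psi(\xi u\xi^{-1})=\psi(u)^p$, the operator $\xi\varphi$ sends eigenvectors for $N'$ to eigenvectors for $\xi N'\xi^{-1}$. On eigenvectors for $N_0$, we let $\Phi$ be $\xi\varphi$ followed by the trace to $N_0$.

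\begin{definit}
We put $V_{A,\kappa}(\pi):=(\pi_A^{N_0=\psi})^{\Phi=1}$ and
$$W_{A,\kappa}(\pi):=\varinjlim_{N'}\,(\pi\otimes_{\Fp}\Omega_A)^{N'=\psi},$$
where $N'$ runs through the compact open subgroups of $N$ and the transition maps are the traces.
\end{definit}

\begin{lem}\label{discrete}
The natural maps
$$V_{A,\kappa}(\pi)\longrightarrow\big((\pi\otimes\Omega_A)^{N_0=\psi}\big)^{\Phi=1}\longrightarrow W_{A,\kappa}(\pi)^{\xi\varphi=1}$$
are bijective.
\end{lem}
\begin{proof}
Fix coset representatives to extend $\Phi$ to an additive operator on $\pi_A$ with $|\Phi v|\le|v|^p$. A $\Phi$-fixed element of $\pi\otimes\Omega_A$ then has a unique $\Phi$-fixed lift, namely $v=\lim\Phi^mv_0$ for any lift $v_0$. The function $\delta(v):=\sup_{u\in N_0}|uv-\psi(u)v|$ satisfies $\delta(\Phi v)\le\delta(v)^p$. If the class of $v$ is an eigenvector, then $\delta(v)<1$ by compactness, so $\delta(v)=0$. Thus the first map is bijective. So is the second, because the subgroups $\xi^{-m}N_0\xi^m$ exhibit $W_{A,\kappa}(\pi)$ as the direct limit of $(\pi\otimes\Omega_A)^{N_0=\psi}$ along $\Phi$.
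\end{proof}

In particular $V_{A,\kappa}$ is left exact and commutes with direct sums. For $g=(g_i)\in\Gamma^{n-1}$ put $\kappa g:=(\kappa_ig_i)$ and $\lambda(g):=\prod_i\lambda_i(\varepsilon(g_i))$. Acting on $W$, the element $\lambda(g)$ gives an isomorphism $V_{A,\kappa g}(\pi)\to V_{A,\kappa}(\pi)$. Hence a continuous automorphism $\gamma$ of $A$ with $\gamma\kappa=\kappa g$ acts on $V_{A,\kappa}(\pi)$ by
$$[\gamma]:=\lambda(g)\circ\gamma.$$
Note that $[\varphi]=\xi\varphi=1$.

Let $E_1$, $E_2$ be valued fields containing $\Fpbar$. Their finite-dimensional $\Fpbar$-subspaces have orthogonal bases. In such bases the tensor norm on $E_1\otimes_{\Fpbar}E_2$ is
\begin{equation}\label{tensor}
\Big|\sum c_{ab}\,x_a\otimes y_b\Big|=\max_{c_{ab}\ne0}|x_a||y_b|.
\end{equation}
It is multiplicative, since the graded ring $\gr E_1\otimes_{\Fpbar}\gr E_2$ is a domain. This defines the fields $\KK\subseteq C$ of the introduction. We equip them with the tuple $\kappa$ of inclusions of the factors, and put $V:=V_{\KK,\kappa}$ and $V_C:=V_{C,\kappa}$. The group $\GG$ acts continuously on $\KK$, so it acts smoothly on $V(\pi)\subseteq\pi\otimes\Omega_\KK$. By Ax's theorem, $V(\pi)$ is the space of $\Gal(\overline\KK/\KK)$-invariants of $V_C(\pi)$.

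From now on $k$ is a finite field of characteristic $p$.

\begin{prop}\label{ps}
Let $\chi$ be a smooth $k^\times$-valued character of the diagonal torus and $\pi:=\Ind_{B^-}^G\chi$. Then $V(\pi)=V_C(\pi)$ is the character $\boxtimes_j(\chi\circ\lambda_j)$ of $\GG$.
\end{prop}
\begin{proof}
View $f\in V_C(\pi)$ as a continuous function $G\to k\otimes C$. The character $\psi$ is non-trivial on the stabilizer in $N_0$ of any point of $B^-\backslash G$ outside the open cell. So $f$ vanishes there, and $f\vert_N$ tends to $0$ at infinity. If $u\in N\setminus N_0$, the sets $\xi^{-m}uN_0\xi^m$ go to infinity, so $f(u)=(\Phi^mf)(u)$ is zero. Thus $f$ is supported on $B^-N_0$ and is determined by $c:=f(1)$. The equation $\Phi f=f$ becomes $\chi(\xi)\varphi(c)=c$, whose solutions form a $k$-line in $k\otimes\Fpbar$. If $g\in\GG$ acts on $\Fpbar$ by $\varphi^{-m}$, it multiplies $c$ by $\chi(\lambda(g))\chi(\xi)^m$, as required.
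\end{proof}

The same computation gives $V(\pi\otimes\eta\circ\det)\cong V(\pi)\otimes(\boxtimes_j\eta^j)$ for any $\pi$ and any smooth character $\eta$.

\subsection{Some estimates on Whittaker vectors}\label{estimates}

We show that $\Phi$-fixed vectors are analytic and that their $N$-translates are linearly independent. Here and in \S\ref{localresult}, $A$ is a perfectoid $C$-algebra with $|ca|=|c||a|$ for $c\in C$ and $a\in A$, and $\kappa$ comes from $C$.

Let $r<1$ be the common value of the $|t_i|$. By (\ref{tensor}), the closure $C_1$ of $\Fp(t_1,\dots,t_{n-1})$ in $C$ has uniformizer $t_1$, and its residue field $k_1$ is purely transcendental on the classes of $t_2/t_1,\dots,t_{n-1}/t_1$. In particular
\begin{equation}\label{size}
\Big|\prod_i(1+t_i)^{x_i}-1\Big|=r^{p^{\nu}},\qquad\nu:=\min_iv_p(x_i).
\end{equation}
Let $\Lambda:=\Fp[[K_1]]$, with maximal ideal $\ga$. By Lazard's theory, $\gr\Lambda$ is the polynomial ring on the symbols $X_{ab}$ of the elements $\exp(pE_{ab})-1$. For $v\in\pi_A$ put
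$$h_a(v):=\sup_{g\in K_a}|gv-v|,\qquad\|v\|':=\max\Big(|v|,\ \sup_{a\ge1}r^{-p^a}h_a(v)\Big),$$
$$\|v\|:=\sup_{l\ge0,\ \mu\in\ga^l}r^{-pl}|\mu v|.$$
Both norms are $K_0$-invariant. We have $\|v\|'\le\|v\|$, since $g-1\in\ga^{p^{a-1}}$ for $g\in K_a$. Define
$$\Ho(\pi,A):=\{v\in\pi_A^{N_0=\psi}:\|v\|'<\infty\},\qquad\An_a(\pi,A):=\{v\in\pi_A^{N_a=\psi}:\|v\|<\infty\}.$$

\begin{lem}\label{holder}
We have $V_{A,\kappa}(\pi)\subseteq\Ho(\pi,A)$.
\end{lem}
\begin{proof}
For $a\ge n$ we have $K_a=B_a^-N_a$, $N_a\subseteq\xi N_0\xi^{-1}$ and $\xi^{-1}B_a^-\xi\subseteq B_a^-$. As $N_0$ normalizes $K_a$, a vector $v=\Phi v$ satisfies
$$h_a(v)\le h_a(\xi\varphi v)\le\max\big(h_a(v)^p,\ r^{p^a}|v|^p\big).$$
For large $a$ we have $h_a(v)<1$, and hence $h_a(v)\le r^{p^a}|v|^p$.
\end{proof}

\begin{lem}\label{analytic}
If $p^{m-1}\ge n^2$, there is a constant $c_m$ such that for all $v\in\Ho(\pi,A)$,
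$$\|\Phi^mv\|\le\|(\xi\varphi)^mv\|\le c_m(\|v\|')^{p^m}.$$
In particular $V_{A,\kappa}(\pi)\subseteq\An_0(\pi,A)$.
\end{lem}
\begin{proof}
Put $w:=(\xi\varphi)^mv$ and $c:=(\|v\|')^{p^m}$. The first inequality holds because $\Phi^mv$ is a trace of $w$. For $b\in B_a^-$ we have $|bw-w|\le c\,r^{p^{a+m}}$. Let $\mathfrak b$ be the maximal ideal of $\Fp[[B_1^-]]$. If $n^2p^{a-1}\le l<n^2p^a$, then $\mathfrak b^l$ has zero image in $\Fp[B_1^-/B_a^-]$, and $p^{a+m}\ge pl$. Therefore $|\mu w|\le c\,r^{pl}$ for $\mu\in\mathfrak b^l$ and $l\ge n^2$.

Choose $e\ge1$ with $N_e\subseteq\xi^mN_0\xi^{-m}$. Looking at symbols, we see that $\ga^l$ is topologically spanned by products $\mu_0\mu_1\mu_2$ of total degree $\ge l$. Here $\mu_0$ lies in a fixed finite set, $\mu_1$ is a monomial in $\Fp[[B_1^-]]$, and $\mu_2$ is a monomial in the elements $\exp(p^eE_{ab})-1$ with $a<b$. Each of the latter has degree $p^{e-1}$ and acts on $w$ by a scalar of norm $\le r^{p^e}$. The second inequality follows.
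\end{proof}

\begin{lem}\label{independent}
The sum $\sum_{u\in N/N_0}u\Ho(\pi,C)$ is direct. In particular $\Phi^m$ is injective on $\Ho(\pi,C)$ for all $m$.
\end{lem}
\begin{proof}
Suppose that $\sum_{i=1}^lu_iv_i=0$, with $v_i\in\Ho(\pi,C)$ nonzero, the cosets $u_iN_0$ distinct and $l\ge2$ minimal. We may assume $u_1=1$. By minimality, $u_2v_2,\dots,u_lv_l$ are linearly independent over $C$.

Let $\theta>0$ be the maximum of $-v_p((u_i^{-1})_{ab})/(b-a)$ over all $i$ and all $a<b$, and let it be attained at $(i_0,a,b)$. For a matrix $Y$ put $w(Y):=\min_{c,d}(v_p(Y_{cd})+\theta(d-c))$. Then $w(YY')\ge w(Y)+w(Y')$ and $w(u_i^{\pm1})\ge0$. Take $Y:=E_{b,a+1}$, and put $Y_i:=u_i^{-1}Yu_i$ and $\nu:=\lceil w(Y)\rceil$. The entries of $Y_i$ on or below the diagonal have valuation $\ge\nu$. On the other hand $(Y_{i_0})_{a,a+1}=(u_{i_0}^{-1})_{ab}$ has valuation $w(Y)-\theta<\nu$. So the elements $z_i:=\prod_c(1+t_c)^{(Y_i)_{c,c+1}}$ satisfy $z_1=1$ and, by (\ref{size}), $|z_{i_0}-1|>r^{p^\nu}$.

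For large $e$ we can write $1+p^eY_i=b'u'$, with $b'\in B^-_{e+\nu}$ and $u'\in N$. The entries of $u'$ above the diagonal are those of $p^eY_i$ up to $O(p^{2e})$. Hence
$$(1+p^eY)u_iv_i=z_i^{p^e}u_iv_i+O(r^{p^{e+\nu}}).$$
Summing over $i$ gives $\sum_{i\ge2}(z_i-1)^{p^e}u_iv_i=O(r^{p^{e+\nu}})$ as $e\to\infty$. By linear independence $|z_i-1|\le r^{p^\nu}$ for all $i$, a contradiction.

Finally, $(\xi\varphi)^{-m}\Phi^m$ is the trace from $N_0$ to $\xi^{-m}N_0\xi^m$, which gives the last assertion.
\end{proof}

\subsection{A local result}\label{localresult}

We prove finiteness, exactness and a criterion for non-vanishing. We keep the notation of \S\ref{estimates}.

For a matrix $X$, let $X^{(p)}$ be the matrix of $p$-th powers of its entries. Let $\mathcal N\subseteq{\rm Spec}\,\gr\Lambda$ be the cone of matrices $X=(X_{ab})$ such that $X+yX^{(p)}$ is nilpotent, where $y$ is an indeterminate. If $\pi$ is admissible over $k$, then $\pi^\vee:=\Hom_{\Fp}(\pi,\Fp)$ is a finitely generated right $\Lambda$-module.

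\begin{definit}
We let $\CC$ be the category of admissible smooth representations $\pi$ of $G$ over $k$ such that $\gr\pi^\vee$ is supported on $\mathcal N$.
\end{definit}

This is a Serre subcategory, as the support does not depend on the choice of a good filtration. It contains the principal series, whose supports are unions of nilradicals of Borel subalgebras defined over $\Fp$.

\begin{lem}\label{slice}
Let $c_1,\dots,c_{n-1}$ be nonzero elements of an algebraically closed field of characteristic $p$ such that the $c_a^{p-1}$ are distinct. Only finitely many $X\in\mathcal N$ satisfy $X_{a,a+1}=c_a$ for all $a$ and $X_{ab}=0$ for $b>a+1$.
\end{lem}
\begin{proof}
View the transpose $\phi$ of $X+yX^{(p)}$ as a map $\OO^n\to\OO(1)^n$ on $\mathbb P^1$, and let $E_\bullet$ be the standard flag. Then $\phi(E_a)\subseteq E_{a+1}(1)$. The induced map on graded pieces is $c_a+yc_a^p$, which has a single zero $y_a$, and the $y_a$ are distinct. Generically $\phi^m$ is injective on $E_{n-m}$. As $\phi$ is nilpotent, $F_m:=\ker\phi^m$ has rank $m$, and the determinant of $F_m\to\OO^n/E_{n-m}$ vanishes on an effective divisor $D_m$. We have $D_0=D_n=0$.

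The generic isomorphisms
$$F_m/F_{m-1}\longleftarrow F_m\cap E_{n-m+1}\longrightarrow E_{n-m+1}/E_{n-m}$$
identify $F_m/F_{m-1}$ with $\OO(D_{m-1}-D_m)$. They identify $\phi:F_{m+1}/F_m\to(F_m/F_{m-1})(1)$ with multiplication by $c_{n-m}+yc_{n-m}^p$. Hence
$$2D_m-D_{m-1}-D_{m+1}\le[y_{n-m}].$$
Suppose that some point occurs in some $D_m$. Sum these inequalities at that point, from the first to the last index at which its multiplicity is maximal. The left side is $\ge2$ and the right side is $\le1$, which is absurd.

So all $D_m$ vanish, and $F_\bullet$ is a constant flag opposite to $E_\bullet$. Taking $y=0$ and $y=\infty$, we see that it is the flag of kernels of both ${}^tX$ and ${}^tX^{(p)}$. It is therefore defined over $\Fp$. Two solutions with the same flag differ by an endomorphism which preserves $E_\bullet$ and strictly lowers $F_\bullet$, so they are equal.
\end{proof}

\begin{lem}\label{tor}
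For $a\ge1$ there is a nonzero Banach space $Q_a$ over $C_1$, with a left action of $\Lambda$, such that:
\begin{enumerate}
\item[\textup{(i)}] for $\pi$ admissible, $\An_a(\pi,A)$ is the Banach space of bounded $C_1$-linear maps $\pi^\vee\otimes_\Lambda Q_a\to A$;
\item[\textup{(ii)}] for $\pi\in\CC$, the space $\pi^\vee\otimes_\Lambda Q_a$ is finite-dimensional and $\dim\Tor_1^\Lambda(\pi^\vee,Q_a)=O(p^{a(D-1)})$ as $a\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $b^\alpha$ denote the ordered monomials in the elements $\exp(pE_{cd})-1$. Let $\Lambda_1$ be the Banach algebra of series $\sum x_\alpha b^\alpha$ with $x_\alpha\in C_1$ and $|x_\alpha|r^{p|\alpha|}\to0$. The reduction of its unit ball is $k_1[x]$, where $x_{cd}:=X_{cd}/t_1^p$. A vector $v\in\pi_A$ is a continuous additive map $\pi^\vee\to A$, and $\|v\|$ is the norm of its extension to $\pi^\vee\otimes_\Lambda\Lambda_1$. So (i) holds if $Q_a$ is the quotient of $\Lambda_1$ by the closed left ideal generated by the $u-\psi(u)$ for $u\in N_a$.

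The character $\psi$ extends continuously to the closed subalgebra generated by $N_a$. Moreover $\Lambda_1$ has an orthogonal basis of monomials as a right module over this subalgebra. Hence the unit ball $Q_a^\circ$ has reduction
$$k_1[x]/(f_{cd}^q)_{c<d},\qquad q:=p^{a-1},$$
where $f_{c,c+1}:=x_{c,c+1}-(t_c/t_1)^p$ and $f_{cd}:=x_{cd}$ for $d>c+1$.

Choose a filtered free resolution of $\pi^\vee$ lifting a graded free resolution of $\gr\pi^\vee$. Tensor it with $Q_a$, and give a generator of degree $l$ the norm $r^{pl}$. The unit balls form a complex of $t_1$-adically complete torsion-free modules. Its reduction computes the Koszul homology $H_\bullet(f^q;P)$ of $P:=\gr\pi^\vee\otimes k_1$. If $\pi\in\CC$, this homology is finite-dimensional by Lemma \ref{slice}. By Nakayama's lemma,
$$\dim_{C_1}\Tor_i^\Lambda(\pi^\vee,Q_a)\le\dim_{k_1}H_i(f^q;P).$$
The $f$-adic completion $\widehat P$ is finitely generated over the power series ring $k_1[[f]]$ in $D$ variables. Any finitely generated module $P'$ over this ring satisfies $\dim P'/(f^q)P'={\rm rk}(P')q^D+O(q^{D-1})$. Applying this to $\widehat P$ and to a first syzygy of $\widehat P$ gives $\dim H_1(f^q;P)=O(q^{D-1})$.
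\end{proof}

\begin{thm}\label{local}
Let $\pi\in\CC$.
\begin{enumerate}
\item[\textup{(i)}] The space $V_C(\pi)$ is finite-dimensional and $V_C(\pi)\otimes_{\Fp}C=\An_0(\pi,C)$.
\item[\textup{(ii)}] If $A^{\varphi=1}=\Fp$, then $V_C(\pi)=V_{A,\kappa}(\pi)$.
\end{enumerate}
Moreover, the functor $V_C$ is exact on $\CC$.
\end{thm}
\begin{proof}
Write $\An_a:=\An_a(\pi,C)$ and $\Ho:=\Ho(\pi,C)\supseteq\An_0$. For $a\ge1$ the space $\An_a$ is finite-dimensional by Lemma \ref{tor}. The $p$-group $N_0/N_a$ acts on it by $\psi(u)^{-1}u$, with invariants $\An_0$. So $\dim\An_a\le p^{aD}\dim\An_0$.

For large $m$, the map $(\xi\varphi)^m$ followed by the trace to $N_a$ sends $\Ho$ into $\An_a$, by Lemma \ref{analytic}. By Lemma \ref{independent} it is injective, and the translates of its image by $N_0/N_a$ are independent. So $\dim\An_a\ge p^{aD}\dim\Ho$. Therefore
\begin{equation}\label{count}
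\Ho=\An_0,\qquad\dim\An_a=p^{aD}\dim\An_0.
\end{equation}
For all large $m$, $\Phi^m$ is an injective semilinear endomorphism of $\An_0$, hence a bijection. Thus $\Phi$ is a semilinear bijection of $\An_0$, and Lang's theorem gives (i).

Lemma \ref{tor} gives $\An_1(\pi,A)=\An_1\otimes_CA$. Taking invariants under $N_0/N_1$, we get $\An_0(\pi,A)=V_C(\pi)\otimes_{\Fp}A$. By Lemma \ref{analytic} this gives (ii).

Let $0\to\pi'\to\pi\to\pi''\to0$ be exact in $\CC$. By (\ref{count}) and the long exact sequence for Tor,
$$0\le p^{aD}\big(\dim V_C(\pi')+\dim V_C(\pi'')-\dim V_C(\pi)\big)\le\dim\Tor_1^\Lambda(\pi'^\vee,Q_a).$$
The right side is $O(p^{a(D-1)})$, so the dimensions add up. As $V_C$ is left exact, it is exact.
\end{proof}

\begin{prop}\label{nonzero}
Let $\Pi\ne0$ be an admissible smooth representation of $G$ over $k$ such that $\Pi^\vee$ is free over $\Lambda$. Let $y_1,\dots,y_h$ be commuting locally nilpotent $G$-endomorphisms of $\Pi$, with common kernel $\pi$. If $\pi\in\CC$, then $V_C(\pi)\ne0$.
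\end{prop}
\begin{proof}
Suppose that $V_C(\pi)=0$. By (\ref{count}) and Lemma \ref{tor}, $\pi^\vee\otimes Q_1=0$. So the $y_i$ define a surjection $(\Pi^\vee\otimes Q_1)^h\to\Pi^\vee\otimes Q_1$. By the open mapping theorem there is $\delta>0$ such that $\max_i\|y_iw\|\ge\delta\|w\|$ for all $w\in\An_1(\Pi,C)$.

Since $\Pi^\vee$ is free, $\An_1(\Pi,C)\ne0$. The $p$-group $N_0/N_1$ fixes a nonzero vector $v$ of this space, so $v\in\An_0(\Pi,C)$. Choose $e$ with $(y_1,\dots,y_h)^e\Pi^\vee\subseteq\Pi^\vee\ga$. Then $\|y^\alpha v\|\le r^{p\lfloor|\alpha|/e\rfloor}\|v\|$. For large $m$ and all $l$, Lemma \ref{analytic} gives
$$\delta^l\|\Phi^mv\|\le\max_{|\alpha|=l}\|\Phi^my^\alpha v\|\le c_m\big(r^{p\lfloor l/e\rfloor}\|v\|\big)^{p^m}.$$
By Lemma \ref{independent}, $\Phi^mv\ne0$. Letting $l\to\infty$, we get $\delta\le r^{p^{m+1}/e}$ for all large $m$, which is absurd.
\end{proof}

\section{A symmetry of Whittaker coefficients}\label{geometry}

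We prove that, in the Whittaker coefficient of a Shimura variety of signature $(j,n-j)$, the untilt can be exchanged with the $j$-th variable of $\psi$.

\subsection{The geometric setting}\label{geoset}

We list what we need from Shimura varieties and state the result. We fix $j\in\{1,\dots,n-1\}$.

Vector bundles are taken on the relative Fargues--Fontaine curve. We write $\OO^\flat$ for the structure sheaf on the v-site of perfectoid spaces of characteristic $p$. We recall the following from \cite[\S II.2]{FS}. The map $x\mapsto\log[x]$ identifies $1+\OO^{\flat\circ\circ}$ with the sheaf $H^0(\OO(1))$, and the sheaf $H^1(\OO)$ vanishes. A continuous map $\kappa_0:C_0\to A$ gives an untilt $S^\sharp$ of $S:=\Spa(A,A^\circ)$. If $s:=\kappa_0(\zeta)-1$, then $S^\sharp$ is the divisor of $\tau_s:=\log[1+s]$. Restriction to this divisor gives an exact sequence of v-sheaves
\begin{equation}\label{fundamental}
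0\longrightarrow\Qp\tau_s\longrightarrow H^0(\OO(1))\overset{\theta}{\longrightarrow}\OO^\sharp\longrightarrow0.
\end{equation}

Let $\mathcal I$ be a v-stack over $\Fp$ with a vector bundle $\mathcal E$ of rank $n$. Let $X\to{\rm Spd}\,\Qp$ classify an untilt $S^\sharp$, a point $x\in\mathcal I(S)$, and an injection $\alpha:\mathcal E_x\to\OO^n$ whose cokernel is locally free of rank $j$ on $S^\sharp$. The group $G$ acts by $\alpha\mapsto g\alpha$. We make the following assumptions.
\begin{enumerate}
\item[(A1)] The space $X$ is $G$-equivariantly the inverse limit of a tower $(\Sh_K)_{K\subseteq G}$ of smooth proper varieties over $\Qp$, with finite \'etale transition maps. The automorphism of $X$ which applies Frobenius to the untilt and fixes $(x,\alpha)$ is the absolute Frobenius.
\item[(A2)] A commutative $\kbar$-algebra $\TT'$ acts through finite \'etale correspondences of $(\mathcal I,\mathcal E)$. Put $\widetilde H^q:=\varinjlim_KH^q_{\text{\'et}}(\Sh_{K,\overline\Q_p},\kbar)$. There are a maximal ideal $\m'$ of $\TT'$ and an integer $q_0$ such that $\widetilde H^q_{\m'}=0$ for $q<q_0$ and
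$$\widetilde H^{q_0}[\m']\cong\sigma\otimes_{\kbar}\pi,$$
where $\sigma$ is a finite-dimensional representation of $\gp$ and $\pi$ is a smooth representation of $G$.
\end{enumerate}

\begin{definit}
Let $\kappa_0,\kappa_1:C_0\to A$ send $\zeta$ to $1+s$ and $1+t$. We say that they are \emph{disjoint} if there is an integer $c_0$ such that $(1+s)^a-(1+t)$ divides $s^{c_0}$ in $A^\circ$ for all $a\in\Qp$, and likewise with $s$ and $t$ exchanged.
\end{definit}

Disjointness is preserved when either map is composed with an element of $\Gamma$.

\begin{thm}\label{exchange}
Let $\kappa_0,\kappa_1,\dots,\kappa_{n-1}:C_0\to A$ be pairwise disjoint. Put $\kappa:=(\kappa_1,\dots,\kappa_{n-1})$, and let $\kappa'$ be $\kappa$ with $\kappa_j$ replaced by $\kappa_0$. There is an isomorphism, functorial in $A$,
$$\Theta_{\kappa_0,\kappa}:\sigma\otimes V_{A,\kappa}(\pi)\overset{\sim}{\longrightarrow}\sigma\otimes V_{A,\kappa'}(\pi).$$
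If $g_0\in\Gamma$, $g\in\Gamma^{n-1}$, and $g'$ is $g$ with $g_j$ replaced by $g_0$, then
\begin{equation}\label{equivariance}
\Theta_{\kappa_0,\kappa}\circ\big(\sigma(g_0)\otimes\lambda(g)\big)=\big(\sigma(g_j)\otimes\lambda(g')\big)\circ\Theta_{\kappa_0g_0,\kappa g}.
\end{equation}
\end{thm}

The proof occupies the rest of this section.

\subsection{Some preliminaries}\label{prelim}

We express $\sigma\otimes V_{A,\kappa}(\pi)$ as a cohomology group and stratify by Schubert cells. We keep the notation of Theorem \ref{exchange}, and write $X_S$ for the base change of $X$ along $\kappa_0$.

All cohomology is v-cohomology. Put $\QQ:=\OO^\flat/\OO^{\flat\circ\circ}$. If a compact subgroup $H\subseteq N$ acts on a space $X'$ over $S$, let $\QQ_\psi$ be the sheaf on $[X'/H]$ of sections $f$ of $\QQ$ with $f(ux)=\psi(u)^{-1}f(x)$. By almost acyclicity of $\OO^{\flat+}$ (\cite[Prop.\ 8.8]{Sc2}), we have $R\Gamma(\Spa(R,R^+),\QQ)=\Omega_R$ for affinoid perfectoid spaces. Computing with hypercovers by totally disconnected spaces, we obtain the following for quasi-compact quasi-separated v-stacks.
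\begin{enumerate}
\item[(Q1)] The cohomology of $\QQ_\psi$ turns cofiltered limits along quasi-compact open immersions or finite \'etale maps into direct limits.
\item[(Q2)] Every class is divisible by $s^{1/p^m}$ for some $m$, since $\Omega_R=C_0^{\circ\circ}\otimes_{C_0^\circ}\Omega_R$ and $C_0^{\circ\circ}$ is flat. The same holds with supports in a closed subset with quasi-compact complement.
\item[(Q3)] $H^q(X_S,\QQ)\otimes_{\Fp}\kbar=\widetilde H^q\otimes_{\Fp}\Omega_A$.
\end{enumerate}
For $A=C_0$, (Q3) is the primitive comparison theorem \cite[Thm.\ 5.1]{Sc1} combined with (Q1). The general case follows by the flat base change $C_0^\circ\to A^\circ$.

For a v-stack $\mathcal X$, we put $H^q_c(\mathcal X,\cdot):=\varinjlim_ZH^q_Z(\mathcal X,\cdot)$. Here $Z$ runs through the closed subsets contained in a quasi-compact open subset. If a closed subgroup $H\subseteq N$ acts on $X'$, we put
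$$\HH^q(X',H):=\varinjlim_{H'}H_c^q([X'/H'],\QQ_\psi).$$
Here $H'$ runs through the compact open subgroups of $H$, and the transition maps are the traces of finite \'etale maps. If $H''$ is a closed normal subgroup of a compact group $H'$, there is a descent spectral sequence
\begin{equation}\label{cech}
E_1^{a,q}=H_c^q\big([X'/H'']\times(H'/H'')^a,\QQ_\psi\big)\Longrightarrow H_c^{a+q}([X'/H'],\QQ_\psi).
\end{equation}
Taking the product with a profinite set amounts to replacing $A$ by an algebra of continuous $A$-valued functions, and this preserves disjointness.

The operator $\xi\varphi$ and the algebra $\TT'$ act on $\HH^q(X_S,N)\otimes\kbar$. By (Q3), (A2) and (\ref{cech}) with $H''=1$, we have
$$\big(\HH^{q_0}(X_S,N)\otimes\kbar\big)_{\m'}=W_{A,\kappa}(\widetilde H^{q_0}_{\m'}).$$
Lemma \ref{discrete} then gives
\begin{equation}\label{identify}
\big(\HH^{q_0}(X_S,N)\otimes\kbar\big)_{\m'}^{\xi\varphi=1}[\m']=\sigma\otimes V_{A,\kappa}(\pi).
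\end{equation}
The space $X_S$ depends only on the divisor $S^\sharp$, so it does not change when $\kappa_0$ is replaced by $\kappa_0g_0$. Under (\ref{identify}), the resulting identity map, from the group for $\kappa_0g_0$ to the group for $\kappa_0$, is $\sigma(g_0)\otimes1$. For $g_0\in\gp$ this is the definition of the Galois action. For $g_0=\varphi$ it follows from (A1), as the absolute Frobenius acts trivially on \'etale cohomology.

The cokernel of $\alpha$ defines a quasi-compact map from $X_S$ to the Grassmannian of rank $j$ quotients of $(\OO^\sharp)^n$. The Schubert cells for $N$ are indexed by the subsets $w\subseteq\{1,\dots,n\}$ of size $j$. The cell $w$ has coordinates $z_{ab}$, for $a<b$ with $a\in w$ and $b\notin w$. The matrix $z$ corresponds to the quotient by $(1+z)\langle e_b:b\notin w\rangle$. Let $X_w\subseteq X_S$ be the preimage of this cell, and write $X^\circ$ for the open one, $w=\{1,\dots,j\}$.

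For an integer $R\ge0$, let $B_R\subseteq X_w$ be the quasi-compact open subset defined by
\begin{equation}\label{balls}
|z_{ab}|\le|p|^{-(R+1/n)(b-a)}.
\end{equation}
Let $Z_R$ be the closed subset defined by the corresponding strict inequalities, imposed at points of all ranks. Both are stable under $\xi^{-R}N_0\xi^R$, and $Z_R\subseteq B_R\subseteq Z_{R+1}$. Suppose that $X'$ is a closed union of cells in which $X_w$ is open. Then $Z_R$ is constructible and stable under specialization in $X'$. So the sets $X'\setminus Z_R$ are quasi-compact and open, and their intersection is $X'\setminus X_w$. By (Q1) we get long exact sequences
\begin{equation}\label{excision}
\cdots\to\HH^q(X_w,N)\to\HH^q(X',N)\to\HH^q(X'\setminus X_w,N)\to\cdots.
\end{equation}

\subsection{The non-open cells}

We prove that only the open cell contributes. We keep the notation of \S\ref{prelim}.

Let $\mathbb D_m$ be the perfectoid disc $\{|x-1|\le|s|^{1/p^m}\}$. An element $a\in p^{-m}\Zp$ acts on it by $x\mapsto(1+s)^ax$.

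\begin{lem}\label{disc}
Let $t$ be one of the $t_i$ and put $\psi(a):=(1+t)^a$. There is an integer $c$ with the following property. For all $m\ge0$ and all affinoid perfectoid $S'=\Spa(R,R^+)$ over $S$, the cohomology of $\QQ_\psi$ on $[\mathbb D_{m,S'}/p^{-m}\Zp]$ lies in degrees $0$ and $1$ and is killed by $s^{c/p^m}$.
\end{lem}
\begin{proof}
We find $c$ depending only on $p$ and the constant $c_0$ of disjointness. Replacing $(s,t)$ by $(s^{1/p^m},t^{1/p^m})$, we may then assume $m=0$. Let $R'$ be the ring of functions on the disc, $q:=(1+s)^{-1}$, and $(\gamma f)(x):=f(qx)$. The cohomology is that of the two-term complex given by $\gamma-(1+t)$ on $\Omega_{R'}$. It suffices to invert this operator on $R'$, with a bound depending only on $p$ and $c_0$.

Put $e_l:=s^{-l}\prod_{i=0}^{l-1}(x-q^i)$. This is a monic polynomial of degree $l$ in $(x-1)/s$ with integral coefficients. So the elements $x^ae_l$, for $a\in\Z[1/p]\cap[0,1)$ and $l\ge0$, form a topological $R^\circ$-basis of a lattice lying between $s^2R'^\circ$ and $R'^\circ$. We have
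$$(\gamma-(1+t))(x^ae_l)=\big(q^{a+l}-(1+t)\big)x^ae_l+q^{a+l-1}\frac{q^l-1}{s}\,x^ae_{l-1}.$$
Write this operator as $\Delta+T$, with $\Delta$ diagonal. By disjointness, $s^{c_0}\Delta^{-1}$ preserves the lattice. The element $q^l-1$ is divisible by $s^{p^{v_p(l)}}$. Hence $(\Delta^{-1}T)^h$ is divisible by $s^{E(h)-c_0h}$, where
$$E(h):=\sum_{i\ge1}(p^i-p^{i-1})\lfloor h/p^i\rfloor.$$
As $E(h)/h\to\infty$, the geometric series for $(1+\Delta^{-1}T)^{-1}$ converges, with a bound of the required kind.
\end{proof}

\begin{prop}\label{vanishing}
If $w\ne\{1,\dots,j\}$, then $\HH^q(X_w,N)=0$ for all $q$. Consequently $\HH^q(X^\circ,N)\overset{\sim}{\to}\HH^q(X_S,N)$.
\end{prop}
\begin{proof}
Choose $i$ with $i\notin w$ and $i+1\in w$. Let $\mathfrak u$ be the space of matrices supported on the entries $(a,b)$ with $a\le i<b$, and put $U:=1+\mathfrak u(\Qp)$. Call $z_{ab}$ a \emph{Levi coordinate} if $b\le i$ or $a>i$. These coordinates are invariant under the algebraic group $1+\mathfrak u$. The matrix
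$$Y(z):=(1+z)E_{i,i+1}(1+z)^{-1}$$
lies in $\mathfrak u$, depends only on the Levi coordinates, and has $(i,i+1)$-entry $1$.

\smallskip\noindent
Step 1: We enlarge the action of $U$ on $X_w$.\\
Over the space of Levi coordinates, let $\mathcal U$ be the additive group of $u\in\mathfrak u\otimes H^0(\OO(1))$ such that $\theta(u)\in\OO^\sharp Y(z)$. It contains $U$ as $\mathfrak u(\Qp)\tau_s$. We claim that $\alpha\mapsto(1+u/\tau_s)\alpha$ defines an action of $\mathcal U$ on $X_w$.

This can be checked on the completion along $S^\sharp$, where we trivialize $\OO(1)$. Lift $z$ to a matrix $\tilde z$ over $B_{\rm dR}^+$ of the same shape. The image of $\alpha$ is $(1+\tilde z)\Xi$, where $\Xi$ is spanned by the $\tau_se_a$ for $a\in w$ and the $e_b$ for $b\notin w$. Write $u=cY(\tilde z)+\tau_su'$, with $c\in B_{\rm dR}^+$ and $u'\in\mathfrak u(B_{\rm dR}^+)$. Then
$$(1+u/\tau_s)(1+\tilde z)\Xi=(1+u')(1+\tilde z)(1+cE_{i,i+1}/\tau_s)\Xi=(1+u')(1+\tilde z)\Xi.$$
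This is a point of the same cell, with the same Levi coordinates. The claim follows.

\smallskip\noindent
Step 2: We prove that $\HH^q(X_w,U)=0$.\\
Let $\eta$ be a class, with support $Z$. Choose $R$ such that the Levi coordinates have norm $<|p|^{-R}$ on $Z$. Let $X'\subseteq X_w$ be the open subset where they have norm $\le|p|^{-R}$; we work over this range of Levi coordinates. For $m'\ge m$, let $\mathcal U'\subseteq\mathcal U$ be the subgroup of matrices $(\log[x_{ab}])$ with $x_{i,i+1}\in\mathbb D_m$ and all other $x_{ab}\in\mathbb D_{m'}$. It is quasi-compact, and $U':=\mathcal U'\cap U$ is compact and open in $U$.

The matrix $Y(z)$ is bounded, and the images of the $\mathbb D_{m'}$ under $\theta\circ\log[\cdot]$ contain arbitrarily large discs. So (\ref{fundamental}) shows that, for $m'$ large compared with $m$, the entry $x_{i,i+1}$ gives an isomorphism
$$\mathcal U'/U'\cong\mathbb D_m/p^{-m}\Zp.$$
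For large $m$, after replacing $Z$ by $U'Z$, the class $\eta$ comes from $H^q_Z(\mathcal X,\QQ_\psi)$, where $\mathcal X:=[X'/U']$.

Let $\mathcal T$ be the quotient of the fibre product $\mathcal U'\times X'$ by the action $(u,x)\mapsto(u_1uu_2^{-1},u_2x)$ of $U'\times U'$. The maps $(u,x)\mapsto ux$ and $(u,x)\mapsto x$ induce $p_1,p_2:\mathcal T\to\mathcal X$, and the identity of $\mathcal U'$ gives a common section $\delta$. After base change to $X'$, the map $p_2$ has fibre $\mathbb D_m/p^{-m}\Zp$, on which $p_1^*\QQ_\psi$ is the sheaf of Lemma \ref{disc} for $t=t_i$. So the sheaves $R^qp_{2*}p_1^*\QQ_\psi$ vanish for $q>1$ and are killed by $s^{c/p^m}$.

Since $\mathcal U'$ is quasi-compact, all coordinates are bounded on $\mathcal U'Z$. Let $Z'$ be defined by the strict bound $|p|^{-R}$ on the Levi coordinates and a large strict bound on the others. Then $Z'$ is $U'$-stable and $p_1^{-1}(Z)\subseteq p_2^{-1}(Z')$. The map which enlarges supports from $Z$ to $Z'$ factors as
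$$H^q_Z(\mathcal X,\QQ_\psi)\overset{p_1^*}{\longrightarrow}H^q_{p_2^{-1}(Z')}(\mathcal T,p_1^*\QQ_\psi)\overset{\delta^*}{\longrightarrow}H^q_{Z'}(\mathcal X,\QQ_\psi).$$
By the Leray spectral sequence, the middle group is killed by $s^{2c/p^m}$. Hence every element of $\HH^q(X_w,U)$ is killed by $s^{1/p^m}$ for all $m$. By (Q2) this group is zero.

\smallskip\noindent
Step 3: We conclude.\\
Write $N=N'\ltimes U$, with $N'$ block diagonal, and fix a compact open subgroup $H$ of $N'$. Apply (\ref{cech}) to $U'\subseteq HU'$, for $U'$ compact open in $U$ and normalized by $H$, and pass to the limit over $U'$. The $E_1$-term vanishes by Step 2, applied over the bases $S\times H^a$. The limit over $H$ gives $\HH^q(X_w,N)=0$. The last assertion follows from (\ref{excision}).
\end{proof}

\subsection{The open cell}

We prove Theorem \ref{exchange}. We keep the notation of \S\ref{prelim} and put $t:=t_j$. We now let $MU$ be the upper parabolic subgroup of type $(j,n-j)$, and put $N_M:=N\cap M$.

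\begin{proof}[Proof of Theorem \ref{exchange}]
Step 1: We describe the quotient of $X^\circ$ by $U$.\\
Let $Y$ be the v-stack over $S$ which classifies a point $x$ of $\mathcal I$ and an exact sequence
$$0\longrightarrow\OO(-1)^j\overset{\iota}{\longrightarrow}\mathcal E_x\overset{\varrho}{\longrightarrow}\OO^{n-j}\longrightarrow0.$$
It does not depend on any untilt. An element $(m_1,m_2)\in M$ acts by $(\iota,\varrho)\mapsto(\iota m_1^{-1},m_2\varrho)$.

Write $\alpha=(\beta,\varrho):\mathcal E_x\to\OO^j\oplus\OO^{n-j}$. Then $(x,\alpha)$ lies in $X^\circ$ if and only if $\varrho$ is surjective and $\beta$ maps $\ker\varrho$ isomorphically onto $\tau_s\OO(-1)^j$. Thus $X^\circ$ classifies a point of $Y$ and a map $\beta:\mathcal E_x\to\OO^j$ with $\beta\iota=\tau_s$. Such maps exist locally because $H^1(\OO)=0$, and any two differ by $u\varrho$ with $u\in{\rm M}_{j,n-j}(\Qp)$. So $X^\circ\to Y$ is an $M$-equivariant $U$-torsor.

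\smallskip\noindent
Step 2: We describe the sheaf on $Y$.\\
Let $\mathcal P\to Y$ classify the maps
$$\gamma:\mathcal E_x\to\OO(1)^j\quad\text{with}\quad\gamma\iota=\tau_s\tau_t.$$
It is a torsor under the matrices $c\in{\rm M}_{j,n-j}(H^0(\OO(1)))$, acting by $\gamma\mapsto\gamma+c\varrho$. The group $M$ acts on it by $\gamma\mapsto m_1\gamma$. Write the lower left entry of $c$ as $\log[x(c)]$; it is invariant under $N_M$. Let $\QQ_Y$ be the sheaf on $Y$ of sections $f$ of $\QQ$ on $\mathcal P$ such that
$$f(\gamma+c\varrho)=x(c)^{-1}f(\gamma).$$
We descend it to $[Y/H]$, for $H\subseteq N_M$ compact, using the character $\psi\vert_H$.

The map $X^\circ\to\mathcal P$ given by $\beta\mapsto\tau_t\beta$ carries the action of $1+u\in U$ to that of $c=\tau_tu$, and $x(\tau_tu)=\psi(1+u)$. So $\QQ_Y$ pulls back to $\QQ_\psi$ on $[X^\circ/HU']$, for any compact open $U'\subseteq U$ normalized by $H$.

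\smallskip\noindent
Step 3: We compare cohomology.\\
Write $\xi^{-R}N_0\xi^R=H_RU_R$, with $H_R\subseteq N_M$ and $U_R\subseteq U$. The group $U$ acts on the coordinates $z_{ab}$ by translations. Since $0<(b-a)/n<1$ in (\ref{balls}), the translates of $B_R$ by $U/U_R$ are pairwise disjoint. So $[B_R/U_R]\to Y$ is an open immersion. The translates of $Z_R$ form a locally finite family, so the image $\overline Z_R$ of $Z_R$ in $Y$ is closed. By excision,
$$H^q_{Z_R}([X^\circ/H_RU_R],\QQ_\psi)=H^q_{\overline Z_R}([Y/H_R],\QQ_Y).$$
On classes supported on $Z_R$, the trace from $U_R$ to $U_{R+1}$ becomes the enlargement of supports on $Y$. Indeed, the covering in question is an open immersion on $[B_R/U_R]$. The images of the $B_R$ exhaust $Y$, so the $\overline Z_R$ are cofinal among the supports defining $H_c$. With Proposition \ref{vanishing} we obtain
\begin{equation}\label{symmetric}
\HH^q(X_S,N)\cong\varinjlim_{H\subseteq N_M}H_c^q([Y/H],\QQ_Y).
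\end{equation}

\smallskip\noindent
Step 4: We exchange $s$ and $t$.\\
The right side of (\ref{symmetric}) depends on $\kappa_0$ and $\kappa_j$ only through the product $\tau_s\tau_t$. So do the actions on it of $\TT'$, of $\xi\varphi$, and of the $\lambda_i(a)$ for $i\ne j$. Indeed, they are induced by correspondences of $\mathcal I$, by the Frobenius of $\QQ$, and by the action of $M$ on $\mathcal P$. Apply (\ref{identify}) and (\ref{symmetric}) to both $(\kappa_0,\kappa)$ and $(\kappa_j,\kappa')$. This gives $\Theta_{\kappa_0,\kappa}$, functorially in $A$, and proves (\ref{equivariance}) when $g_0=g_j=1$.

Let $h\in\Gamma$ and $a:=\varepsilon(h)$. Replacing either $\kappa_0$ by $\kappa_0h$, or $\kappa_j$ by $\kappa_jh$, multiplies $\tau_s\tau_t$ by $a$. In the first case consider the identity of $X^\circ$, and in the second the action of $\lambda_j(a)$ on $X^\circ$. In both cases the induced map from the new $\mathcal P$ to the old one is
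$$(\iota,\varrho,\gamma)\longmapsto(a^{-1}\iota,\varrho,\gamma).$$
Under (\ref{identify}), this map is $\sigma(h)\otimes1$ in the first case and $1\otimes\lambda_j(a)$ in the second. The two cases are interchanged on the other side of $\Theta$. This proves (\ref{equivariance}).
\end{proof}

\section{Local-global compatibility}\label{global}

We check that the results of sections \ref{functor} and \ref{geometry} apply to Hecke eigenspaces, and we prove the main theorem.

\subsection{The global setting}\label{setting}

We define $\pi(\rbar)$ and show that it lies in $\CC$.

Let $F^+\ne\Q$ be totally real, and let $F/F^+$ be a CM extension in which the places above $p$ split. Let $\mathsf G/F^+$ be an outer form of $\GL_n$, with an isomorphism $\mathsf G_F\cong\GL_n$. We assume that it is compact at all infinite places and quasi-split at all finite places. Fix $v\vert p$ with $F_v^+=\Qp$, and a place $\tilde v\vert v$ of $F$. This identifies $\mathsf G(F_v^+)$ with $G$.

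Let $\rbar:\gF\to\GL_n(k)$ be continuous and satisfy (H1) and (H2). Let $\rhobar$ be its restriction at $\tilde v$, and $\gl$ the place of $F^+$ below the place in (H1). Let $U^v=\prod_{w\ne v}U_w$ be compact and open. We assume it is \emph{sufficiently small}: $U_w$ is pro-$\ell$ for $w\vert\ell$, and at the places above some prime not dividing $p\ell$ it is a deep enough congruence subgroup. In particular all the levels below are neat.

For a ring $R$, let $S(U^v,R)$ be the module of locally constant $R$-valued functions on $\mathsf G(F^+)\backslash\mathsf G(\mathbb A_{F^+}^\infty)/U^v$. Let $\TT$ be the polynomial $W(k)$-algebra on the usual Hecke operators $T_w^{(i)}$. Here $w$ runs through the places of $F$ which are split over $F^+$ and lie outside a finite set containing the bad places and those above $p\ell$. Let $\m\subseteq\TT$ be the maximal ideal modulo which the characteristic polynomial of $\rbar$ at a geometric Frobenius at $w$ is
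$$\sum_i(-1)^i{\rm Norm}(w)^{i(i-1)/2}T_w^{(i)}X^{n-i}.$$
We assume that $\pi(\rbar):=S(U^v,k)[\m]$ is nonzero.

\begin{prop}\label{inC}
We have $\pi(\rbar)\in\CC$ and $V_C(\pi(\rbar))\ne0$.
\end{prop}
\begin{proof}
Let $\widehat S$ be the $p$-adic completion of $S(U^v,W(k))_\m$, and let $M$ be its $W(k)$-dual. As the level is neat, $M$ is finite free over $W(k)[[K_1]]$. The closure $\widehat\TT$ of the Hecke algebra on $\widehat S$ is a quotient of the deformation ring of $\rbar$, by the existence of Galois representations for $\mathsf G$ (\cite[Thm.\ 7.2.1]{EGH}). Choose a surjection $W(k)[[y_1,\dots,y_h]]\to\widehat\TT$. Then $M/(p,y)M$ is dual to $\pi(\rbar)$.

We check the hypothesis of Proposition \ref{casimir} by the argument of \cite{DPS}. Let $\mathsf c$ be central in the enveloping algebra. The $K_1$-algebraic vectors of $\widehat S\otimes\overline\Q_p$ are sums of classical eigenforms. On such a form, $\mathsf c$ acts by a fixed symmetric polynomial in the Hodge--Tate weights at $\tilde v$ (\emph{loc.\ cit.}). By Sen's theory in families, this is the value of an analytic function on the generic fibre of ${\rm Spf}\,\widehat\TT$. Lift that function to a function $z$ on the open unit polydisc.

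Some power of $(y)$ maps $M$ into its radical, so $z(y)$ converges on $M\otimes D(K_1)$, where $D(K_1)$ is the algebra of locally analytic distributions. Thus $\mathsf c-z(y)$ is a matrix of distributions which kill all polynomial functions on $K_1$. Polynomials are dense in the locally analytic functions by Amice's theorem, so $\mathsf c=z(y)$.

Proposition \ref{casimir} now gives $\pi(\rbar)\in\CC$. Proposition \ref{nonzero}, applied to $\widehat S/p$, gives the non-vanishing.
\end{proof}

\subsection{Shimura varieties of signature $(j,n-j)$}

We realize $\pi(\rbar)$ in every signature. We keep the notation of \S\ref{setting}, fix $j$, and put $\sigma_j:=\Lambda^j\rbar\otimes\omega^{j(j-1)/2}\otimes\kbar$.

\begin{prop}\label{realize}
There are data satisfying \textup{(A1)} and \textup{(A2)} in which $\sigma$ is the restriction of $\sigma_j$ at $\tilde v$, and $\pi^{\oplus a}\cong(\pi(\rbar)\otimes\kbar)^{\oplus a'}$ for some integers $a,a'\ge1$.
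\end{prop}
\begin{proof}
Step 1: We choose the Shimura datum.\\
Let $\mathsf G_j$ be the inner form of $\mathsf G$ with the following local components. It has signature $(j,n-j)$ at one infinite place and is compact at the others. It agrees with $\mathsf G$ at the finite places other than $\gl$. At $\gl$ it has invariant $\pm j/n$, with the sign chosen below. It exists because the only obstruction is a parity condition for even $n$ (\cite[\S2]{Cl}), and each of the two changes contributes $j$ to it.

The group ${\rm Res}_{F^+/\Q}\mathsf G_j$ carries a Shimura datum of abelian type with reflex field $F$, whose Hodge cocharacter satisfies $\mu^{-1}=\lambda_j$ at the chosen place. We follow the sign conventions of \cite{Ki}. Its Shimura varieties $\Sh$ are projective, as $F^+\ne\Q$. We choose the sign at $\gl$ so that the group $J_b$ of the basic $\mu^{-1}$-admissible class $b$ at $\gl$ is $\GL_n(\Q_\ell)$.

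\smallskip\noindent
Step 2: We recall the description of the cohomology at $\ell$.\\
Let $Z$ be the torus of elements of $F$ with norm in $\Q^\times$. As in \cite{RSZ}, $Z\times{\rm Res}\,\mathsf G_j$ carries a datum of PEL type. Over $\overline\Q$, its Shimura varieties are products of $\Sh$ with a finite set. Let $\mathcal F$ be the direct image of $\kbar$ under the map from its Igusa stack at $\ell$ to the stack of bundles. We use two facts, both compatible with Hecke correspondences away from $\ell$.
\begin{enumerate}
\item[(a)] The cohomology at infinite level at $\ell$ is a shift of $i_1^*T\mathcal F$. Here $T$ is the geometric Hecke operator attached to $\mu$, and $i_1$ is the inclusion of the trivial stratum (\cite[Thm.\ IV]{DHKZ1}).
\item[(b)] The stalks of $\mathcal F$ are the cohomology of Igusa varieties (\cite[\S8.5]{DHKZ1}). By basic uniformization (\cite[Thm.\ 6.30]{RZ}), the basic Igusa variety is a finite union of copies of the finite adelic quotient of an inner form $I$. This form is compact modulo centre at infinity, is $J_b$ at $\ell$, and is unchanged elsewhere.
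\end{enumerate}
The basic locus is non-empty, as it contains the reductions of the CM points which are elliptic at $\ell$. By the Hasse principle for adjoint groups, $I\cong Z\times{\rm Res}\,\mathsf G$. We use this to identify $\mathsf G_j$ with $\mathsf G$ away from $\gl$ and infinity.

On the factors at $\ell$ other than $\gl$, the cocharacter $\mu$ is central and $T$ is a translation. We take invariants under a pro-$\ell$ level on these factors. Then $\mathcal F$ is a sheaf on $\Bun_{\GL_n}$ over $\Q_\ell$, and $i_b^*\mathcal F$ is a finite sum of copies of the automorphic forms on $\mathsf G$ of infinite level at $\gl$.

\smallskip\noindent
Step 3: We compute the supercuspidal part of the cohomology.\\
By (H1), local-global compatibility and \cite{Vi}, the $\m$-part of $i_b^*\mathcal F$ lies in the block $\mathcal B$ of a supercuspidal $\kbar$-representation of $\GL_n(\Q_\ell)$. This block is equivalent to the category of modules over $R:=\kbar[\Z\times\Z/p^c]$, for some $c\ge0$ (\cite[Appendix B]{Da}). The reduced quotient of $R$ is $\kbar[x^{\pm1}]$, so finitely generated projective $R$-modules are free.

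The corresponding connected component of the stack of Langlands parameters consists of irreducible parameters. Indeed, the restriction to the prime-to-$p$ part of inertia is locally constant, and by Clifford theory it detects irreducibility in characteristic $p$. This component is therefore a $\mathbb G_m$-gerbe over an affine scheme.

By the spectral action (\cite[Ch.\ X]{FS}), the component cuts out a direct factor $\mathcal D$ of $D(\Bun_{\GL_n},\kbar)$ which is stable under Hecke operators. Let $e$ be the projector onto $\mathcal D$. It also defines an idempotent in the Bernstein centre of $\mathsf G_j(F_\gl^+)$. The category $\mathcal D$ contains $i_{b!}\mathcal B$, and its objects are supported on the basic strata (\cite[Thms.\ IX.7.4, IX.7.2]{FS}). In particular $e\mathcal F=i_{b!}ei_b^*\mathcal F$.

Let $T^\vee$ be the adjoint of $T$. Both $TT^\vee$ and $T^\vee T$ are given by the endomorphism bundle of the $j$-th exterior power of the universal parameter. This bundle descends to the affine scheme. So on $\mathcal D$ these functors are direct summands of a finite sum of copies of the identity, and conversely.

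Let $U'$ be an open pro-$\ell$ subgroup of $\mathsf G_j(F_\gl^+)$. The functor $\rho\mapsto(i_1^*Ti_{b!}\rho)^{U'}$ on $\mathcal B$ is $R\Hom(P,\rho)$, where $P$ is the $\mathcal B$-component of
$$i_b^*\,T^\vee\,i_{1!}\big(e\cdot\text{c-Ind}_{U'}\kbar\big).$$
Hecke operators preserve compact objects, so $P$ is a perfect complex of $R$-modules. As $\text{c-Ind}_{U'}\kbar$ is projective, the previous paragraph shows that $P$ has no self-extensions in nonzero degree. A minimal complex over a local ring with extreme terms in degrees $i<i'$ has a nonzero self-extension of degree $i'-i$. Hence $P$ is a shift of a free module. It is nonzero for small $U'$, since $T$ is conservative on $\mathcal D$. We fix such a $U'$.

The functor $\rho\mapsto\rho^{U_\gl}$ on $\mathcal B$ is also represented by a free module of finite rank, which is nonzero because $\pi(\rbar)\ne0$. So suitable multiples of these two functors are naturally isomorphic, up to a shift. Let $\widetilde H^q$ be the cohomology of $\Sh$ with level $U'$ at $\gl$, level $U_w$ at $w\ne v,\gl$, and infinite level at $v$. By naturality, there are $q_0$ and $a_1,a_2\ge1$ such that $e\widetilde H^q_\m=0$ for $q\ne q_0$, and there is a $G\times\TT$-equivariant isomorphism
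\begin{equation}\label{transfer}
(e\widetilde H^{q_0}_\m)^{\oplus a_1}\cong S(U^v,\kbar)_\m^{\oplus a_2}.
\end{equation}

\smallskip\noindent
Step 4: We check (A1) and (A2).\\
Put $\TT':=(\TT\otimes\kbar)[e]$ and $\m':=(\m,e-1)$. We apply the Eichler--Shimura relation with torsion coefficients (\cite[\S1.4]{DHKZ2}) at the good places $w$ of degree one. It says that the geometric Frobenius is killed by the characteristic polynomial of ${\rm Norm}(w)^{j(n-j)/2}$ times the $j$-th exterior power of the Satake parameter. Modulo $\m$, this is the characteristic polynomial of Frobenius on $\sigma_j$. By the Chebotarev theorem and Proposition \ref{typic},
$$\widetilde H^{q_0}[\m']=\sigma_j\otimes\pi,\qquad\pi:=\Hom_{\gF}(\sigma_j,\widetilde H^{q_0}[\m']).$$
Now (\ref{transfer}) gives the relation between $\pi$ and $\pi(\rbar)$.

Finally we use the Igusa stack at $\tilde v$ (\cite[\S1.2]{DHKZ2}). The Shimura variety of infinite level at $p$ is the fibre product, over the stack of bundles, of this stack and the Schubert cell of $\mu^{-1}$. This description is Hecke equivariant, and the absolute Frobenius of the Igusa stack acts trivially on the fibre product (\cite[Def.\ 5.4]{Ki}). At the places above $p$ other than $v$, the cocharacter $\mu$ is trivial, so the bundles there are torsors under $\mathsf G(F_w^+)$. Let $\mathcal I$ be obtained by adding a reduction of these torsors to $U_w$, and let $\mathcal E$ be the bundle at $v$. Then (A1) and (A2) hold.
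\end{proof}

\begin{rem}
Reversing the sign of $\mu$ reverses both the direction of $\alpha$ and the representation of the dual group in the Eichler--Shimura relation. One can check on $\GL_1$ that we have matched them correctly. There $\alpha$ is a $\Qp^\times$-multiple of $\log[\zeta]$, so an element $g$ of inertia acts as $\varepsilon(g)\in\GL_1(\Qp)$.
\end{rem}

\subsection{A global result}

We prove the main theorem. We keep the notation and assumptions of \S\ref{setting}.

\begin{thm}\label{main}
The space $V(\pi(\rbar))$ equals $V_C(\pi(\rbar))$, it is finite-dimensional and nonzero, and
$$V(\pi(\rbar))^{\oplus\dim L(\rhobar)}\cong L(\rhobar)^{\oplus\dim V(\pi(\rbar))}$$
as representations of $\GG$ over $k$. If $L(\rhobar)\otimes\kbar$ has an irreducible constituent of multiplicity one, then $V(\pi(\rbar))\cong L(\rhobar)^{\oplus d}$ for an integer $d\ge1$.
\end{thm}
\begin{proof}
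By Proposition \ref{inC} and Theorem \ref{local}, $V_C(\pi(\rbar))$ is finite-dimensional and nonzero. By Proposition \ref{realize}, there is a nonzero multiple $\pi$ of $\pi(\rbar)\otimes\kbar$ for which the conclusion of Theorem \ref{exchange} holds for every $j$. Put $L:=L(\rhobar)\otimes\kbar$ and $\mathbf V:=V_C(\pi)$.

\smallskip\noindent
Step 1: We construct a connected base.\\
For $y>0$, let $\nu_y$ be the tensor norm on $C\otimes_{\Fpbar}C$ attached to $|\cdot|$ on the first factor and $|\cdot|^y$ on the second. It is multiplicative and, by (\ref{tensor}), depends continuously on $y$. For a compact interval $I\subseteq(0,\infty)$, let $A_I$ be the completion of the fraction field of $C\otimes_{\Fpbar}C$ for the norm $\sup_{y\in I}\nu_y$. This is a perfectoid algebra with two maps $\iota_1,\iota_2:C\to A_I$. For $\iota_2$ we use the norm $\sup_y\nu_y^{1/y}$, which defines the same topology.

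Suppose that $a\in A_I$ satisfies $a^p=a$. For $c\in\Fp$, the function $y\mapsto\nu_y(a-c)$ is continuous with values in $\{0,1\}$, hence constant. The product of these functions is zero, so $a\in\Fp$. By Theorem \ref{local}(ii), the maps $\iota_1$ and $\iota_2$ give isomorphisms
$$V_{A_I,\iota_1\kappa}(\pi)\cong\mathbf V\cong V_{A_I,\iota_2\kappa}(\pi).$$

The $2(n-1)$ maps $\iota_1\kappa_i$ and $\iota_2\kappa_i$ are pairwise disjoint. Indeed, if two of them send $\zeta$ to $1+s$ and $1+t$, then (\ref{tensor}) gives $\nu_y((1+s)^a-(1+t))\ge\nu_y(t)$ for all $a\in\Qp$.

\smallskip\noindent
Step 2: We exchange all the variables.\\
Apply Theorem \ref{exchange} for $j=1,\dots,n-1$ in turn, exchanging $\iota_1\kappa_j$ with $\iota_2\kappa_j$. The composite is an isomorphism $L\otimes V_{A_I,\iota_1\kappa}(\pi)\to L\otimes V_{A_I,\iota_2\kappa}(\pi)$. By Step 1 it is a linear automorphism $\Theta$ of $L\otimes\mathbf V$. By functoriality for the maps $A_I\to A_{I'}$, where $I'\subseteq I$, it does not depend on $I$.

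Let $\gamma$ be a continuous $\Fpbar$-linear automorphism of $C$ with $\gamma\kappa=\kappa g$, for some $g\in\Gamma^{n-1}$. It raises the norm to some power $c$, so $\gamma\otimes1$ gives an isomorphism $A_I\to A_{cI}$. This isomorphism carries $\iota_1$ to $\iota_1\gamma$ and $\iota_2$ to $\iota_2$. Functoriality and (\ref{equivariance}), applied with $g_0=1$ for each $j$, give
\begin{equation}\label{final}
\Theta\circ(1\otimes[\gamma])=(L(g)\otimes1)\circ\Theta.
\end{equation}

\smallskip\noindent
Step 3: We conclude.\\
Taking $\gamma\in\Gal(\overline\KK/\KK)$ in (\ref{final}) shows that this group acts trivially on $\mathbf V$. Thus $V(\pi(\rbar))=V_C(\pi(\rbar))$.

Now let $g\in\GG$ act on $\Fpbar$ by $\varphi^m$, with $m\in\Z$. Extend it from $\KK$ to an isometry $\gamma$ of $C$, and apply (\ref{final}) to $\gamma\varphi^{-m}$. As $[\varphi]=1$ and $\varphi$ acts trivially on $L$, we get $\Theta\circ(1\otimes g)=(L(g)\otimes1)\circ\Theta$. Such $g$ are dense in $\GG$, so $\mathbf V^{\oplus\dim L}\cong L^{\oplus\dim\mathbf V}$. The theorems of Krull--Schmidt and Noether--Deuring give the isomorphism in the statement.

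If a constituent of $L$ has multiplicity one, its multiplicity in $V(\pi(\rbar))\otimes\kbar$ is $d:=\dim V(\pi(\rbar))/\dim L$. So $d$ is an integer, and we apply the Krull--Schmidt theorem again.
\end{proof}

The multiplicity condition holds as soon as each $\Lambda^j\rhobar$, restricted to inertia and semisimplified, contains some character exactly once.

\begin{cor}
The functor $V$ is exact on the subquotients of finite direct sums of copies of $\pi(\rbar)$. If $\Ind_{B^-}^G\chi$ is a subquotient of $\pi(\rbar)$, then $\boxtimes_j(\chi\circ\lambda_j)$ is a subquotient of $L(\rhobar)$. In particular, if $\rhobar\otimes\kbar$ has no one-dimensional constituent, no principal series is a subquotient of $\pi(\rbar)$.
\end{cor}
\begin{proof}
Since $V_C$ is exact on $\CC$, the equality $V=V_C$ passes to subquotients. This gives the first assertion, and Proposition \ref{ps} gives the second. For the last, restrict to the inertia subgroup of the first factor of $\GG$. We find that $\rhobar$ has a power of $\omega$ as a constituent on inertia, so $\rhobar\otimes\kbar$ has a one-dimensional constituent.
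\end{proof}

\subsection{Some questions}\label{questions}

We indicate what the method leaves open.

When $t_1=\cdots=t_{n-1}$, the hypothesis of Lemma \ref{slice} and the disjointness in Theorem \ref{exchange} both fail for $n>2$. So Theorem \ref{main} does not compute Breuil's functor, and it does not decide the conjecture of \cite{BHHMS} about that functor.

When $\rhobar$ is generic and ordinary, we expect $d$ to be the multiplicity of the representation $\Pi(\rhobar)^{\rm ord}$ of \cite{BH} in $\pi(\rbar)$. We have not proved this.

Finally, one can ask for the analogue of Theorem \ref{main} for Banach representations, with $\KK$ replaced by its ring of Witt vectors. One can also ask whether (H1) and (H2) can be removed. Apart from the irreducibility of $\rbar$, they are used only in Proposition \ref{realize}.

\appendix

\section{A result on infinitesimal characters in families}\label{appA}

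We derive the equations of $\mathcal N$ from an infinitesimal character, extending the method of \cite{So}. Put $\OO:=W(k)$.

\begin{prop0}\label{casimir}
Let $M$ be a finite free right $\OO[[K_1]]$-module with a commuting continuous action of $\OO[[y_1,\dots,y_h]]$. Assume that every central element of the enveloping algebra of $\mathfrak{gl}_n$ acts on $M\otimes D(K_1)$ as $z(y)$, for some series $z$ converging on the open unit polydisc. Then $\gr(M/(p,y)M)$ is supported on $\mathcal N$.
\end{prop0}
\begin{proof}
Step 1: We make the series $z$ bounded.\\
Put $\mathfrak n:=(p,y)$. By the Artin--Rees lemma for central ideals, there is $c$ such that
\begin{equation}\label{AR}
pM\cap\mathfrak n^{l+c}M\subseteq p\,\mathfrak n^lM\quad\text{for all }l.
\end{equation}
Let $u_i$ act on $M[1/p]$ by $y_i^{c+1}/p$, and let $M''$ be the $\OO[[K_1]][u]$-submodule generated by $M$. Then
$$(p,u)M''\subseteq\sum_{a\ge0}p^{-a}\mathfrak n^{1+ca}M.$$
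If an element of this sum lies in $M$, then (\ref{AR}) lets us absorb its term of largest index $a>0$ into the previous one. So $M\cap(p,u)M''\subseteq\mathfrak nM$. As $M$ surjects onto $M''/(p,u)M''$, the module $M/\mathfrak nM$ is a quotient of $M''/(p,u)M''$.

Let $M'$ be the $u$-adic completion of $M''$. It is $p$-torsion-free and finitely generated over $\OO[[K_1]][[u]]=\OO[[H]]$, where $H:=K_1\times\Zp^h$. It suffices to show that the equations of $\mathcal N$ act nilpotently on $\gr(M'/p)$. On $M'$ we have $y_i^{c+1}=pu_i$. So each series $z(y)$ rearranges into an element $z'\in{\rm End}_{\OO[[H]]}(M')[1/p]$.

\smallskip\noindent
Step 2: We compare graded modules.\\
For rational $0<\tau<1$, let $D_\tau$ be the completion of $\OO[[H]][1/p]$ for the valuation
$$\sum x_\alpha b^\alpha\longmapsto\min_\alpha\big(v_p(x_\alpha)+\tau|\alpha|\big).$$
By \cite[Thm.\ 4.5]{ST}, $\gr D_\tau=k[\epsilon^{\pm1}][X,u]$, where $\epsilon$ is the symbol of $p$.

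Choose a filtered free resolution of $M'/p$ whose graded complex resolves $\gr(M'/p)$. Since $M'$ is $p$-torsion-free, it lifts to a resolution $P_2\to P_1\to P_0\to M'$. Give a generator of degree $l$ the valuation $\tau l$. Suppose that $\tau$ is so small that $\tau l<1$ for all generators of the $P_i$. Then the terms of the differentials which are divisible by $p$ do not contribute to their symbols. So the graded complex of $P_\bullet\otimes D_\tau$ is the previous one tensored with $k[\epsilon^{\pm1}]$, and it is exact at $P_1$. By completeness, the map $P_1\otimes D_\tau\to P_0\otimes D_\tau$ is strict. Hence
$$\gr(M'\otimes D_\tau)=\gr(M'/p)[\epsilon^{\pm1}].$$

\smallskip\noindent
Step 3: We compute symbols.\\
Let $e_i$ be the $i$-th coefficient of the characteristic polynomial. Choose a central element $\mathsf c_i$ of degree $i$ in the enveloping algebra, with leading term $e_i((pE_{ab})_{a,b})$. It acts on $M'\otimes D_\tau$ as an endomorphism $z_i'$ from Step 1, because this holds on the image of $M$. The valuation of $z_i'$ is bounded below independently of $\tau$.

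Take $\tau:=1/(p^m(p-1))$. The series $pE_{ab}=\log(\exp(pE_{ab}))$ then has exactly two dominant terms. Its valuation is $1/(p-1)-m$, and its symbol is
$$\epsilon^{-m}\big(X_{ab}^{p^m}+\epsilon^{-1}X_{ab}^{p^{m+1}}\big).$$
For large $m$, the leading term of $\mathsf c_i$ therefore dominates both the other terms and $z_i'$. It follows that
$$e_i\big(X^{(p^m)}+\epsilon^{-1}X^{(p^{m+1})}\big)$$
kills $\gr(M'/p)[\epsilon^{\pm1}]$. So each of its coefficients with respect to $\epsilon^{-1}$ kills $\gr(M'/p)$. These coefficients are the $p^m$-th powers of the equations of $\mathcal N$.
\end{proof}

\section{A result on Galois representations}\label{appB}

We show that, under (H2), the Eichler--Shimura relation determines the Galois action.

\begin{prop0}\label{typic}
Assume \textup{(H2)}, and let $\sigma$ be a twist of $\Lambda^j\rbar\otimes\kbar$ by a character. Let $\vartheta$ be a smooth representation of $\gF$ over $\kbar$. Assume that $\vartheta(g)$ is killed by the characteristic polynomial of $\sigma(g)$, for all $g$. Then $\vartheta$ is a direct sum of copies of $\sigma$.
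\end{prop0}
\begin{proof}
We may assume that the twist is trivial and that $\vartheta$ is finite-dimensional. Put $q:=|k'|$ and $m:=\binom nj\le2^{n-1}$. Let $T$ be the group of diagonal matrices in the image of $\rbar$, so that this image is $T\cdot\SL_n(k')$. Let $\chi_I$, for $|I|=j$, be the weights of $T$ on $\sigma$. The ratio of two of them has order $\ge(q-1)/2$.

\smallskip\noindent
Step 1: We treat the case where $\ker\rbar$ acts trivially.\\
Let $\chi$ be a weight of $T$ on $\vartheta$. The $m$ subgroups $\ker(\chi/\chi_I)$ cover $T$. One of them has index $\le m$, and then the others have index $\ge(q-1)/2m$. If all were proper, we would get $1\le\frac12+\frac{2m(m-1)}{q-1}$, contradicting $q>4^n$. So $\chi$ is one of the $\chi_I$.

For a root $\alpha$, decompose $\vartheta=\vartheta_{-1}\oplus\vartheta_0\oplus\vartheta_1$ under $\alpha^\vee(k'^\times)$. The augmentation ideal $J$ of the group algebra of the root subgroup is generated by eigenvectors $Y_l$ of weight $2p^l$, for $p^l<q$. They can be normalized so that $u_\alpha(x)\equiv1+\sum_lx^{p^l}Y_l$ modulo $J^2$. Comparing weights modulo $q-1$, we find that $Y_l$ acts by zero for $l>0$. Likewise $Y_0$ kills $\vartheta_0\oplus\vartheta_1$ and maps $\vartheta_{-1}$ to $\vartheta_1$. Thus $u_\alpha(x)$ acts as $1+xY_0$.

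The element $n_\alpha:=u_\alpha(1)u_{-\alpha}(-1)u_\alpha(1)$ is then trivial on $\vartheta_0$. It maps $\vartheta_1$ to $\vartheta_{-1}$, and expanding it gives $u_{-\alpha}(x)v=v-xn_\alpha v$ for $v\in\vartheta_1$. So the subrepresentation generated by a weight vector is spanned by its translates under monomial matrices, and it has dimension $\le m$.

Apply this to $(v,e_I)\in\vartheta\oplus\sigma$, where $v$ has weight $\chi_I$ and $e_I$ is the standard basis vector. The subrepresentation it generates surjects onto $\sigma$. It is therefore the graph of a map $\sigma\to\vartheta$ sending $e_I$ to $v$. Hence $\vartheta$ is a sum of copies of $\sigma$.

\smallskip\noindent
Step 2: We treat the general case.\\
The normal subgroup $\ker\rbar$ acts unipotently, hence trivially on irreducible subquotients. By Step 1 these are all isomorphic to $\sigma$. It remains to show that $\ker\rbar$ acts trivially when $\vartheta$ is a self-extension of $\sigma$. Write $\vartheta(g)=(1+\epsilon c(g))\sigma(g)$, with $\epsilon^2=0$.

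Since $m(m-1)<q-1$, there is $g_0$ such that $\sigma(g_0)$ is diagonal with distinct eigenvalues. For $g\in\ker\rbar$, the eigenvalues of $\vartheta(gg_0)$ in $\kbar[\epsilon]$ must be those of $\sigma(g_0)$. So $c(g)+c(g_0)$ has zero diagonal. Taking also $g=1$, we see that $c(g)$ has zero diagonal. Conjugating by $\SL_n(k')$, we find that the multilinear form
$$(w_1,\dots,w_n)\longmapsto c(g)(w_1\wedge\cdots\wedge w_j)\wedge w_{j+1}\wedge\cdots\wedge w_n$$
vanishes on all bases of $k'^n$. Its product with the determinant has degree $\le2<q$ in each coordinate and vanishes at all $k'$-points. So the form is zero, and $c(g)=0$.
\end{proof}

\begin{thebibliography}{BHHMS}

\bibitem[AL1]{AL1} J. Ansch\"utz, A.-C. Le Bras, \emph{Averaging functors in Fargues' program for $\GL_n$}, preprint, 2021.

\bibitem[AL2]{AL2} J. Ansch\"utz, A.-C. Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}, arXiv:2111.11116.

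\bibitem[BR]{BR} L. Berger, S. Rozensztajn, \emph{Super-H\"older vectors and the field of norms}, Algebra Number Theory 19 (2025).

\bibitem[BLR]{BLR} N. Boston, H. Lenstra, K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem[Br]{Br} C. Breuil, \emph{Induction parabolique et $(\varphi,\Gamma)$-modules}, Algebra Number Theory 9 (2015).

\bibitem[BH]{BH} C. Breuil, F. Herzig, \emph{Ordinary representations of $G(\Qp)$ and fundamental algebraic representations}, Duke Math. J. 164 (2015).

\bibitem[BHHMS]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, Mem. Amer. Math. Soc. (2025).

\bibitem[Cl]{Cl} L. Clozel, \emph{Repr\'esentations galoisiennes associ\'ees aux repr\'esentations automorphes autoduales de $\GL(n)$}, Publ. Math. IH\'ES 73 (1991).

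\bibitem[Co]{Co} P. Colmez, \emph{Repr\'esentations de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).

\bibitem[DHKZ1]{DHKZ1} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[DHKZ2]{DHKZ2} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[Da]{Da} J.-F. Dat, \emph{Th\'eorie de Lubin--Tate non ab\'elienne $\ell$-enti\`ere}, Duke Math. J. 161 (2012).

\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v sk\=unas, B. Schraen, \emph{Infinitesimal characters in arithmetic families}, J. reine angew. Math. (2025).

\bibitem[Em]{Em} M. Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.

\bibitem[EGH]{EGH} M. Emerton, T. Gee, F. Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).

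\bibitem[En]{En} J. Enns, \emph{Multiplicities in the ordinary part of mod $p$ cohomology for $\GL_n(\Qp)$}, arXiv:1809.00278.

\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem[HH]{HH} T. Hausel, N. Hitchin, \emph{Very stable Higgs bundles, equivariant multiplicity and mirror symmetry}, Invent. Math. 228 (2022).

\bibitem[HS]{HS} P. van Hoften, J. Sempliner, \emph{A geometric Jacquet--Langlands correspondence for Shimura varieties}, arXiv:2609.08549.

\bibitem[Ho]{Ho} S. Howe, \emph{The completed Kirillov model and local-global compatibility for functions on Igusa varieties}, arXiv:2506.24089.

\bibitem[JNW]{JNW} C. Johansson, J. Newton, C. Wang-Erickson, \emph{Moduli stacks of Galois representations and the $p$-adic local Langlands correspondence for $\GL_2(\Qp)$}, arXiv:2403.19565.

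\bibitem[Ki]{Ki} D. Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.

\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{On Shimura varieties for unitary groups}, Pure Appl. Math. Q. 17 (2021).

\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.

\bibitem[ST]{ST} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Sc1]{Sc1} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[Sc2]{Sc2} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[So]{So} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{Correspondance de Langlands semi-simple pour $\GL(n,F)$ modulo $\ell\ne p$}, Invent. Math. 144 (2001).

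\bibitem[Za]{Za} G. Z\'abr\'adi, \emph{Multivariable $(\varphi,\Gamma)$-modules and smooth $o$-torsion representations}, Selecta Math. 24 (2018).

\bibitem[Zh]{Zh} M. Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

\end{thebibliography}

\end{document}
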